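\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,eucal}

\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}} \nc{\Loc}{\on{Loc}} \nc{\QCoh}{\on{QCoh}}
\nc{\Whit}{\on{Whit}} \nc{\Coh}{\on{Coh}} \nc{\Hom}{\on{Hom}}
\nc{\End}{\on{End}} \nc{\Aut}{\on{Aut}} \nc{\Spr}{\on{Spr}}
\nc{\IC}{\on{IC}} \nc{\Sw}{\on{Sw}} \nc{\ev}{\on{ev}}
\nc{\Spec}{\on{Spec}} \nc{\D}{\on{D}}
\nc{\CA}{{\mathcal A}} \nc{\CC}{{\mathcal C}} \nc{\CF}{{\mathcal F}}
\nc{\CG}{{\mathcal G}} \nc{\CH}{{\mathcal H}} \nc{\CJ}{{\mathcal J}}
\nc{\CK}{{\mathcal K}} \nc{\CL}{{\mathcal L}} \nc{\CM}{{\mathcal M}}
\nc{\CN}{{\mathcal N}} \nc{\CO}{{\mathcal O}} \nc{\CQ}{{\mathcal Q}}
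\nc{\CW}{{\mathcal W}}
\nc{\sC}{{\mathsf C}} \nc{\sG}{{\mathsf G}} \nc{\sH}{{\mathsf H}}
\nc{\sM}{{\mathsf M}} \nc{\sP}{{\mathsf P}} \nc{\sR}{{\mathsf R}}
\nc{\sV}{{\mathsf V}}
\nc{\BF}{{\mathbb F}} \nc{\BA}{{\mathbb A}}
\nc{\uy}{{\underline y}} \nc{\wt}{\widetilde} \nc{\la}{\lambda}
\nc{\La}{\Lambda} \nc{\Ga}{\Gamma} \nc{\sm}{{\on{sm}}}

\begin{document}

\title[Geometric Langlands correspondence with wild ramification]
{Global geometric Langlands correspondence for $GL_n$: the wildly ramified case}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X$ be a projective curve over $\overline{\BF}_p$ and $S$ a non-empty
finite set of its points. Consider perverse sheaves on the moduli of rank $n$
bundles with level structure along $S$ that satisfy a Whittaker condition at
$S$ and are finite under the Hecke functors. We prove that they form a category
equivalent to that of admissible quasi-coherent sheaves on the stack of rank
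$n$ $\ell$-adic local systems on $X-S$, for $\ell\neq 2,p$. Neither the
ramification nor the monodromy of the local systems is restricted. In
particular, multiplicity one holds for Hecke eigensheaves with arbitrary wild
ramification. For holonomic D-modules in characteristic zero we prove that the
same functor is fully faithful.
\end{abstract}

\maketitle

\section{Introduction}

Frenkel and Gaitsgory proposed in \cite{FG2} to attach to a local system on
the punctured disc a category acted on by the loop group, realized by
Kac--Moody modules of critical level. In \cite{FG1} they computed the
spherical part. A Whittaker functor identifies spherical modules with
quasi-coherent sheaves on an ind-scheme of opers, and each fiber category is
therefore zero or the category of vector spaces.

These local categories were introduced for a global purpose. Let $X$ be a
smooth projective connected curve, $S\subset X$ a non-empty finite set, and
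$U=X-S$. According to the Introduction of \cite{FG2}, Hecke eigensheaves with
full level structure along $S$, whose eigenvalue is a sufficiently generic
local system on $U$, should form the tensor product of the local categories.
Each local factor should have a unique Whittaker object (cf.\ \cite{Ra}). So
one expects a unique eigensheaf satisfying a Whittaker condition at $S$.
Letting the eigenvalue vary, one expects an equivalence
\begin{equation}\label{goal}
\boxed{\begin{matrix}\text{automorphic sheaves with a}\\
\text{Whittaker condition at } S\end{matrix}}
\quad\Longleftrightarrow\quad
\boxed{\begin{matrix}\text{quasi-coherent sheaves on the}\\
\text{stack of local systems on } U\end{matrix}}
\end{equation}

We prove a precise form of \eqref{goal} for $GL_n$, with no restriction on the
ramification. Except in Sect.~\ref{de Rham}, the ground field is
$k=\overline{\BF}_p$ and the coefficient field is
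$\La=\overline{\mathbb Q}_\ell$, $\ell\neq p$.

\ssec{The Whittaker part}

For $m\geq1$ let $\Bun_m$ classify triples $(V,\tau,v)$, where $V$ is a rank
$n$ bundle on $X$, $\tau=(e_1,\dots,e_n)$ is a basis of $V|_S$, and $v$ is a
section of $V|_{mS}$ that lifts $e_1$. Let $N$ be the product over $x\in S$ of
the groups of upper triangular unipotent matrices. It acts on $\Bun_m$ by
changing $\tau$. Let $\chi:N\to{\mathbb G}_a$ be the sum of all superdiagonal
entries.

Fix a non-trivial character $\psi$ of $\BF_p$. For a function $h$, write
$\CJ(h)$ for the pull-back under $h$ of the corresponding Artin--Schreier
sheaf. We write $\D^\psi$ for the full subcategory of complexes equivariant
against $\CJ(\chi)$. The maps $\Bun_{m+1}\to\Bun_m$ are affine bundles, so
shifted pull-back is fully faithful and preserves perversity. Let $\Whit$ be
the union over $m$ of the categories of perverse objects of $\D^\psi(\Bun_m)$.

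This level structure is modelled on the Kirillov model. The relevant compact
subgroup is the part of the pro-unipotent Iwahori subgroup that fixes $e_1$.
Every generic irreducible representation of $GL_n$ over a local field has
exactly one line on which this subgroup acts by $\psi\circ\chi$.

Consider the stack of triples $(y,V\subset V')$, where $y\in U$, the quotient
$V'/V$ is the skyscraper at $y$, and $V$ carries a level structure. Let $p$
send such a triple to $V'$, and let $q$ send it to $(y,V)$. The Hecke functor is
$$\sH:\D^\psi(\Bun_m)\to\D^\psi(U\times\Bun_m),\qquad \sH(\CF)=q_!\,p^*\CF[n-1].$$
Its iterates are denoted by $\sH^{\boxtimes e}$. We call $\CF\in\Whit$
{\em Hecke-finite} if there is a finite set of irreducible local systems on $U$
with the following property. For each $e$ and each quasi-compact open
$B\subset\Bun_m$, the restriction of $\sH^{\boxtimes e}(\CF)$ to $U^e\times B$
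lies in the triangulated category generated by the objects
$E_1\boxtimes\dots\boxtimes E_e\boxtimes\CK$, with the $E_i$ in this set. Such
sheaves form a full subcategory $\Whit^{\on{fin}}$.

\ssec{The stack of local systems}

Fix $y_0\in U$ and put $\Ga=\pi_1(U,y_0)$. Let $\sG$ be the group $GL_n$ over
$\La$, and $\sV$ its standard representation. We consider the stack
$\Loc=\Hom(\Ga,\sG)/\sG$ of local systems with restricted variation
\cite{AGKRRV}. As in \cite{FG1}, sheaves on an ind-scheme are discrete modules
over its algebra of functions. We take the following explicit description as
the definition.

An object of $\QCoh(\Loc)$ is an algebraic representation $\sM$ of $\sG$,
together with a $\sG$-linear action of $\Ga$ on $\sM\otimes\sV$, such that:
\begin{itemize}
\item $\sM\otimes\sV$ is a union of continuous finite-dimensional
representations of $\Ga$;
\item the matrix entries $\gamma_{ab}\in\End(\sM)$ of all elements
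$\gamma\in\Ga$ commute with each other.
\end{itemize}
We call $\sM$ {\em admissible} if each irreducible representation of $\sG$
occurs in it with finite multiplicity, and only finitely many irreducible
representations of $\Ga$ occur in $\sM\otimes\sV$.

\medskip

\noindent{\bf Main Theorem.} {\em Assume that $\ell\neq2$. There is an
equivalence
$$\Psi:\Whit^{\on{fin}}\overset{\sim}\longrightarrow\QCoh(\Loc)^{\on{adm}},$$
whose inverse is exact as a functor to perverse sheaves. It takes the fiber of
$\sH(\CF)$ at $y_0$ to $\Psi(\CF)\otimes\sV$, and the monodromy of $\sH(\CF)$
along $U$ to the action of $\Ga$.}

\medskip

As in \cite{FG1}, the functor $\Psi$ is built from Whittaker coefficients.

\ssec{Some corollaries}

Let $E$ be a local system of rank $n$ on $U$. Following \cite{FGV2}, a
{\em Hecke eigensheaf} with eigenvalue $E$ is a perverse
$\CF\in\D^\psi(\Bun_m)$ with an isomorphism $\sH(\CF)\simeq E\boxtimes\CF$,
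whose second iterate is symmetric away from the diagonal of $U^2$. We allow
$\CF=0$. The first corollary is the multiplicity one theorem.

\begin{cor}\label{mult one}
Let $\ell\neq2$, and let $m\geq n+\Sw_x(E)$ for all $x\in S$, where $\Sw_x$ is
the Swan conductor. The category of Hecke eigensheaves on $\Bun_m$ with
eigenvalue $E$ is equivalent to that of finite-dimensional vector spaces. If
$E$ is irreducible, its generator $\Aut_E$ is irreducible on each component of
$\Bun_m$.
\end{cor}

\begin{cor}\label{simple}
For $\ell\neq 2$, the simple objects of $\Whit^{\on{fin}}$ are in bijection
with pairs consisting of a semisimple rank $n$ local system on $U$ and an
irreducible algebraic representation of its automorphism group.
\end{cor}

Let us state the limits of these results. They concern abelian categories, and
only the Whittaker part of the automorphic category. We do not prove the tensor
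product decomposition of \cite{FG2} at full level. In the de Rham setting of
\cite{FG1} we prove that $\Psi$ is fully faithful and that eigensheaves are
unique, but not that $\Psi$ is essentially surjective (Theorem~\ref{dR}).

\ssec{Earlier work}

Unramified eigensheaves for $GL_n$ were constructed by Drinfeld, Laumon,
Frenkel--Gaitsgory--Vilonen and Gaitsgory \cite{Dr1,La1,FGV2,Ga1}. The
unramified $\ell$-adic equivalence for $GL_n$ is due to Gaitsgory and Raskin
\cite{GR}. Eigensheaves with unipotent ramification were constructed by
Drinfeld in rank $2$ and by Heinloth in rank at most $3$ \cite{Dr2,He}, and for
Zariski-dense parameters in the recent preprints \cite{OA}. F{\ae}rgeman
\cite{Fa} constructed eigensheaves for irreducible connections with regular
singularities. Wildly ramified examples come from rigid local systems
\cite{HNY,KY}. We know of no earlier equivalence or multiplicity one theorem
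that allows arbitrary ramification.

Several of our tools are borrowed. The chain of Fourier transforms is Laumon's,
and its use for full faithfulness and for Whittaker models follows Beraldo
\cite{Be}. Proving descent by comparing Euler characteristics is an idea of
\cite{FGV2}, where Lafforgue's theorem is also used to obtain a geometric
statement. Passing to arithmetic local systems by de Jong's conjecture follows
Drinfeld \cite{Dr3}. Recovering a sheaf on $\Loc$ from local systems on the
powers of $U$ goes back to Drinfeld and V.~Lafforgue (see \cite{LZ}).

\ssec{Structure of the proof}

The Whittaker condition at $S$ forces every section in Laumon's construction to
be non-zero at $S$. Each Fourier transform then becomes an equivalence, and no
cleanness or vanishing theorem is needed. In Sect.~\ref{sect Whit} we use this
to describe sheaves on the stack of bundles with a section in terms of
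equivariant local systems on $U^d$.

The ramification matters only when we forget the section. In
Sect.~\ref{sect descent} we reduce this step to the vanishing of certain Euler
characteristics. They depend only on the local system modulo $\ell$, so they
can be computed with automorphic forms. In Sect.~\ref{sect main} we let $d$ go
to infinity and deduce the Main Theorem.

\section{Whittaker sheaves on bundles with a section}\label{sect Whit}

\ssec{Notation}

Complexes on stacks are bounded and constructible on each quasi-compact open
substack. Local systems are placed in degree $0$, and a complex is {\em lisse}
if its cohomology sheaves are local systems. We omit Tate twists. The letter
$T$ denotes a smooth connected variety of parameters, and our functors have
evident versions over $T$.

Put $\omega=\Omega_X(S)$ and $A_i=\omega^{\otimes(1-i)}$. The residue
trivializes these line bundles along $S$. We normalize the degree of rank $n$
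bundles so that $A_1\oplus\dots\oplus A_n$ has degree $0$, and we indicate the
degree by a superscript. Let $\Bun'$ classify triples $(V,\tau,s)$, where
$s\in H^0(X,V)$ and $s|_S=e_1$. The group $N$ and the functor $\sH$ act on
$\Bun'$ as they do on $\Bun_m$.

Let $\mu=(D_1,\dots,D_n)$ be a sequence of effective divisors on $U$. Let
$\CN^\mu$ classify pairs $(V,\tau)$ together with a flag
$V_1\subset\dots\subset V_n=V$ and isomorphisms $V_i/V_{i-1}\simeq A_i(D_i)$,
such that $e_i$ lies in $V_i|_S$ and maps to the generator of $A_i|_S$. The
section $\CO\to\CO(D_1)=V_1$ defines a map $\rho^\mu:\CN^\mu\to\Bun'$. We write
$\CN$ for $\CN^0$.

Call $\mu$ {\em dominant} if $D_1\leq\dots\leq D_n$. The extension
$V_{i+1}/V_{i-1}$ is split along $S$ by $\tau$, so it has a class in
$H^1(X,\Omega_X(D_i-D_{i+1}))$. For dominant $\mu$ this group maps to
$H^1(X,\Omega_X)=k$, and the sum over $i$ is a function $\ev$ on $\CN^\mu$. We
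choose the sign of the trace map so that $u\in N$ changes $\ev$ by $\chi(u)$.
Put
$$\CW_\mu=\rho^\mu_!\,\CJ(\ev),\qquad
c_\mu(\CK)=R\Gamma_c\bigl(\CN^\mu,\rho^{\mu*}\CK\otimes\CJ(-\ev)\bigr).$$

\ssec{The Fourier transform}

Let $\CC_r$ classify coherent sheaves $\CM$ on $X$ of generic rank $r$, locally
free near $S$, with a basis of $\CM|_S$. For a line bundle $A$ trivialized
along $S$, let $\CC_r(A)$ classify in addition a map $A\to\CM$ that takes the
generator of $A|_S$ to the first basis vector. Such a map is injective, so
taking the cokernel gives a map $\CC_r(A)\to\CC_{r-1}$. The categories
$\D^\psi$ on these stacks are defined as above, with $r$ in place of $n$.

\begin{lem}\label{Fourier}
For $r\geq2$, the Fourier transform over $\CC_{r-1}$ is a t-exact equivalence
$$\Phi:\D^\psi(\CC_{r-1}(A\otimes\omega^{-1}))\simeq\D^\psi(\CC_r(A)).$$
It can be computed with either $!$- or $*$-direct image.
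\end{lem}

\begin{proof}
A point of $\CC_r(A)$ over $\CM'$ is an extension of $\CM'$ by $A$ that is
split along $S$. Thus $\CC_r(A)$ is the vector stack attached to
$R\Hom(\CM',A(-S))$. Locally over $\CC_{r-1}$ it has the form $F^1/F^0$, for a
map of vector bundles $F^0\to F^1$. By Serre duality the kernel of the
transposed map is $\Hom(A\otimes\omega^{-1},\CM')$. The Fourier transform on
$F^1$ identifies $F^0$-invariant complexes with complexes on this kernel.

The first row of $N$ is the group $\Hom(\CM'|_S,A|_S)$. It acts by translations
through the connecting homomorphism, whose transpose is restriction to $S$.
Equivariance for the first row therefore means that the transform is supported
on the closed substack $\CC_{r-1}(A\otimes\omega^{-1})$. The remaining rows of
$N$ act compatibly on the two sides. The other assertions are standard
properties of the Fourier transform \cite{La2}.
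\end{proof}

\begin{lem}\label{complete}\hfill

\noindent{\em (a)} If $\CK\in\D^\psi(\Bun')$ and $c_\mu(\CK)=0$ for all
dominant $\mu$, then $\CK=0$.

\noindent{\em (b)} The complex $c_\mu(\CW_\la)$ is zero for $\la\neq\mu$, and
has one-dimensional cohomology for $\la=\mu$.
\end{lem}

\begin{proof}
Let $Z_D\subset\Bun'$ be the locus where the divisor of zeros of $s$ is $D$.
These loci partition the $k$-points of $\Bun'$, and $\rho^\mu$ lands in
$Z_{D_1}$. For $n=1$ each $Z_D$ is a point, and the lemma is clear.

In general $Z_D$ is the part of $\CC_n(\CO(D))$ that lies over vector bundles
in $\CC_{n-1}$. By Lemma~\ref{Fourier}, $\D^\psi(Z_D)$ is the category
$\D^\psi$ for rank $n-1$ bundles $V'$ with a map $A_2(D)\to V'$. After twisting
$V'$ by $A_2(D)^{-1}$, this is the stack $\Bun'$ in rank $n-1$. Let $D_1=D$ and
$\mu'=(D_2-D,\dots,D_n-D)$. The function $\ev$ on $\CN^\mu$ is the sum of the
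Fourier pairing and the function $\ev$ on $\CN^{\mu'}$. Hence, up to shifts,
the equivalence matches $\CW_\mu$ with $\CW_{\mu'}$ and $c_\mu$ with
$c_{\mu'}$. We conclude by induction on $n$.
\end{proof}

\ssec{Laumon's sheaves}

Let $\Coh^d$ be the stack of torsion sheaves of length $d$ on $U$. Let
$\wt{\Coh}{}^d$ classify such sheaves with a complete flag; it maps to $U^d$.
For a complex $\CG$ on $T\times U^d$, let $\Spr(\CG)$ be obtained by pulling
back to $T\times\wt{\Coh}{}^d$ and pushing forward to $T\times\Coh^d$. We
recall the following facts from Springer theory \cite{La1,BM}.

The map $\wt{\Coh}{}^d\to\Coh^d$ is small, and both stacks are smooth of
dimension $0$. For a local system $\CG$, the complex $\Spr(\CG)[\dim T]$ is
thus perverse, and it is the intermediate extension from the multiplicity-free
locus. If $\CG$ is equivariant for the symmetric group $\Sigma_d$, then
$\Sigma_d$ acts on $\Spr(\CG)$. We put $\CL(\CG)=\Spr(\CG)^{\Sigma_d}$.

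Let $\uy\in U^d$ have stabilizer $\Sigma_\uy$ and associated divisor $|\uy|$.
Collections $\la$ of partitions of the multiplicities of $|\uy|$ label the
irreducible representations $M_\la$ of $\Sigma_\uy$. They also label the
torsion sheaves with divisor $|\uy|$. The trivial representation corresponds to
the cyclic sheaf. For the skyscraper $\La_\uy$ and for $z\in T$ we have
\begin{equation}\label{Springer}
\Spr(\La_\uy)=\bigoplus_\la\IC_\la\otimes M_\la,\qquad
\CL(\CG)|_{z,|\uy|}=\bigoplus_\la\IC_\la\otimes(M_\la\otimes\CG_{z,\uy})^{\Sigma_\uy}.
\end{equation}
Here $\IC_\la$ is the intersection cohomology sheaf of the closure of the point
$\la$, with the shift fixed by the first formula.

Call $\la$ {\em short} if each of its partitions has at most $n$ parts. We
identify short $\la$ with dominant $\mu$ such that $\sum D_i=|\uy|$, by means
of the torsion sheaf $\bigoplus\CO_{D_i}$.

\ssec{The functor $\CW$}

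The map $\CC_1(A_n)\to\CC_0$ is a vector bundle of rank $d$ over $\Coh^d$. Pull
back along it, apply $\Phi$ a total of $n-1$ times, and restrict to the open
substack $\Bun'\subset\CC_n(\CO)$. This gives a functor
$$\CW:\D(T\times\Coh^d)\to\D^\psi(T\times\Bun'^{\,d}).$$
It takes perverse sheaves to perverse sheaves shifted by $[-d]$. It takes
irreducible ones to irreducible ones or to zero.

Let $\CQ^d$ classify embeddings $V^0\subset V$, where $V^0\in\CN$, $V$ is a
vector bundle, and $V/V^0\in\Coh^d$. It has maps $\beta$ to $\Coh^d$ and $\rho$
to $\Bun'^{\,d}$, and the function $\ev=\ev(V^0)$. Put $\delta=\dim\CN+(n-1)d$.
Composing the Fourier kernels, we get
\begin{equation}\label{kernel}
\CW(\CL)=\rho_!\bigl(\beta^*\CL\otimes\CJ(\ev)\bigr)[\delta]
=\rho_*\bigl(\beta^*\CL\otimes\CJ(\ev)\bigr)[\delta].
\end{equation}

\begin{lem}\label{CS}
If $\la$ is not short, then $\CW(\IC_\la)=0$. If $\mu$ is short, then
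$\CW(\IC_\mu)\simeq\CW_\mu$ up to a shift.
\end{lem}

\begin{proof}
The sheaf $V/V^0$ is locally generated by $n$ elements. If $\la$ is not short,
no sheaf in the support of $\IC_\la$ has this property.

Let $\mu$ be short. Saturating the flag of $V^0$ in $V$ divides the part of
$\CQ^d$ over $|\uy|$ into finitely many strata. Each maps to some $\CN^\nu$,
with $\nu$ not necessarily dominant, and $\rho$ factors through $\rho^\nu$. A
fiber of this map is the locus of sublattices in a product of semi-infinite
orbits $S^{\nu(y)}$ in affine Grassmannians. On it, $\beta^*\IC_\mu$ is a shift
of the spherical intersection cohomology sheaf of type $\mu$ \cite{Lu}. Up to a
constant, $\ev$ is the non-degenerate character whose conductor is that of the
stabilizer of $V^0$.

The geometric Casselman--Shalika formula says that the compactly supported
cohomology of this fiber vanishes unless $\nu=\mu$. (This is
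\cite[Theorem~1]{FGV1}, in the case $\mu+\nu=0$ of the notation used there.)
For $\nu=\mu$ the support of $\beta^*\IC_\mu$ meets the fiber in the single
point $V^0=\sum_iV_i(-D_i)$, and there $\ev(V^0)=\ev(V)$.
\end{proof}

\ssec{A description of Whittaker sheaves}

Let $\wt\CQ^d=\CQ^d\times_{\Coh^d}\wt{\Coh}{}^d$. It is a tower of $d$
projective bundles over $\CN\times U^d$. Write $\wt\rho$ for its map to
$\Bun'^{\,d}$, and $\sigma$ for its map to $U^d$, which is smooth of relative
dimension $\delta$. Define the coefficient functor
$$\sC:\D^\psi(T\times\Bun'^{\,d})\to\D(T\times U^d),\qquad
\sC(\CK)=\sigma_!\bigl(\wt\rho^{\,*}\CK\otimes\CJ(-\ev)\bigr)[\delta].$$
Thus $\sC=c_0\circ\sH^{\boxtimes d}[\dim\CN]$. By \eqref{kernel}, the right
adjoint of $\sC$ is $\sP=\CW\circ\Spr$.

Over the locus $U^d_\circ$ of distinct points, $\wt\CQ^d$ is a Galois cover of
$\CQ^d$. Hence $\sC(\CK)$ is $\Sigma_d$-equivariant over $T\times U^d_\circ$.
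If $\sC(\CK)$ is lisse, this structure extends uniquely to its cohomology
sheaves on $T\times U^d$.

For an equivariant local system $\CG$ on $T\times U^d$, put
$$\CA(\CG)=\CW(\CL(\CG))=\sP(\CG)^{\Sigma_d}.$$
Let $\epsilon:\sC\CA(\CG)\to\CG$ be adjoint to the inclusion of this direct
summand. On $T\times\Bun'^{\,d}$ we normalize the perverse t-structure so that
$\CK$ is in its heart when $\CK[d+\dim T]$ is perverse. Then $\CA$ is an exact
functor to the heart.

Let $\sR^d_T$ be the category of equivariant local systems on $T\times U^d$ in
whose stalks only short $M_\la$ occur. Equivalently, the stalks along the
diagonal contain no copy of the sign character of $\Sigma_{n+1}$. For example,
$E^{\boxtimes d}$ belongs to $\sR^d_{\on{pt}}$ if $E$ has rank $n$.

\begin{thm}\label{structure}\hfill

\smallskip\noindent{\em (1)} For $\CG\in\sR^d_T$, the map $\epsilon$ is an
equivariant isomorphism.

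\smallskip\noindent{\em (2)} If $\sC(\CK)$ is lisse, then
$\CH^i\sC(\CK)\in\sR^d_T$ and ${}^pH^i(\CK)\simeq\CA(\CH^i\sC(\CK))$.

\smallskip\noindent{\em (3)} The functors $\CA$ and $\sC$ are mutually inverse
equivalences between $\sR^d_T$ and the category of those $\CK$ for which
$\sC(\CK)$ is a local system.
\end{thm}

\ssec{Computation of stalks}

Apply \eqref{Springer} and Lemma~\ref{CS}, with $\psi^{-1}$ in place of $\psi$.
Up to shifts of the summands, we obtain
\begin{equation}\label{stalk C}
\sC(\CK)_{z,\uy}\simeq\bigoplus_{\mu\ \text{short}}c_\mu(\CK_z)\otimes M_\mu .
\end{equation}
In view of Lemma~\ref{complete}(a), the functor $\sC$ is conservative.

Next, let $\CG$ be any equivariant local system. The complex
$c_\mu(\CA(\CG)_z)$ is the compactly supported cohomology of a complex on
$U^{(d)}$, whose stalk at a divisor $D$ is $c_\mu\CW(\CL(\CG)|_{z,D})$. By
\eqref{Springer} and Lemmas~\ref{CS} and \ref{complete}(b), this stalk vanishes
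unless $D=\sum D_i$. So for $|\uy|=\sum D_i$, restriction to this divisor gives,
up to a shift, an isomorphism
\begin{equation}\label{stalk A}
c_\mu(\CA(\CG)_z)\simeq(M_\mu\otimes\CG_{z,\uy})^{\Sigma_\uy}.
\end{equation}
Combining the two formulas, we find that the total dimension of the cohomology
of the stalk is
\begin{equation}\label{dimension}
\dim H^\bullet\bigl(\sC\CA(\CG)_{z,\uy}\bigr)
=\dim\bigl(\text{sum of the short isotypic components of }\CG_{z,\uy}\bigr).
\end{equation}

We need one more observation. The group $\Sigma_d$ acts on
$$\Hom(\CK,\sP(\CG)[i])=\Hom(\sC(\CK),\CG[i]).$$
After restriction to $T\times U^d_\circ$, this action is conjugation by the two
equivariant structures. Indeed, restriction amounts to composing with
$\sP(\CG)\to\sP(j_*j^*\CG)$, where $j$ is the open embedding. On the target,
$\Sigma_d$ acts by deck transformations.

\ssec{Proof of part (1)}

Let $\phi$ be a non-zero linear form on $\CG_{z,\uy}$, regarded as a map
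$\CG\to\La_{z,\uy}$. The composition $\phi\circ\epsilon$ is adjoint to the
image under $\CW$ of
$$\CL(\CG)\to\CL(\CG)|_{z,|\uy|}\to\Spr(\La_{z,\uy}).$$
Apply $c_\mu\circ\CW$ at $z$. By \eqref{stalk A} we obtain the map
$$\on{id}\otimes\phi:(M_\mu\otimes\CG_{z,\uy})^{\Sigma_\uy}\to M_\mu.$$
It is non-zero for some short $\mu$, because $\CG\in\sR^d_T$. Hence
$\phi\circ\epsilon\neq0$ for every $\phi\neq 0$, which means that $\epsilon$ is
surjective on $H^0$ of each stalk. By \eqref{dimension} it is an isomorphism.
It is equivariant over $U^d_\circ$ by the observation above, and hence
everywhere.

\ssec{Proof of parts (2) and (3)}

Suppose that $\sC(\CK)$ is lisse, and let $\CG=\CH^i\sC(\CK)$ be its top
cohomology sheaf. Let $b:\sC(\CK)\to\CG[-i]$ be the projection. Averaging its
adjoint over $\Sigma_d$, we get a map $f:\CK\to\CA(\CG)[-i]$.

Since $b$ is equivariant over $U^d_\circ$, the maps $\epsilon\circ\sC(f)$ and
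$b$ agree there. Both are determined by endomorphisms of the local system
$\CG$, so they agree everywhere. In particular $\epsilon$ is surjective on
stalks, and \eqref{dimension} shows that $\CG\in\sR^d_T$. By part (1), $\sC$
takes the fiber of $f$ to $\tau^{<i}\sC(\CK)$. Part (2) follows by induction on
the number of non-zero cohomology sheaves, since $\sC$ is conservative.

If $\sC(\CK)$ is a local system, the same observation gives
$$\Hom(\CK,\CA(\CG))=\Hom(\sC(\CK),\CG)^{\Sigma_d}.$$
Together with (1) and (2), this proves (3).\qed

\ssec{Translation}

Let $\theta$ be the map $V\mapsto V(y_0)$, on $\Bun'$ or on $\Bun_m$. Define an
exact functor $\partial:\sR^{d+n}_T\to\sR^d_T$ by restricting to
$T\times U^d\times\{y_0\}^n$ and taking the part on which $\Sigma_n$ acts by
the sign.

\begin{lem}\label{translation}
If $\sC(\CK)$ is lisse, then so is $\sC(\theta^*\CK)$, and
$\CH^i\sC(\theta^*\CK)\simeq\partial\,\CH^i\sC(\CK)$ functorially. In
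particular, $\theta^*\CA(\CG)\simeq\CA(\partial\CG)$.
\end{lem}

\begin{proof}
The kernel of $\sH^{\boxtimes n}$ is pulled back from the Springer sheaf on
$\Coh^n\times_{U^{(n)}}U^n$. So $\sH^{\boxtimes n}$ has a $\Sigma_n$-equivariant
structure that extends the obvious one on $U^n_\circ$. By \eqref{Springer}, its
sign component at $(y_0,\dots,y_0)$ is supported where $V'/V\simeq k^n$, that
is, at $V'=V(y_0)$. This component is $\theta^*$; compare
\cite[Proposition~1.5]{FGV2}. Now use $\sC\circ\sH^{\boxtimes n}=\sC$. The two
$\Sigma_n$-equivariant structures on $\CH^i\sC(\CK)$ coincide, since they agree
generically.
\end{proof}

\section{Descent}\label{sect descent}

\ssec{Forgetting the section}

Let $\pi:\Bun'\to\Bun_m$ be given by $v=s|_{mS}$. Let
$\Bun_m^\sm\subset\Bun_m$ be the open substack where $H^1(X,V(-mS))=0$. Over it
$\pi$ is a torsor under the vector bundle with fibers $H^0(X,V(-mS))$. In
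degree $d$ this bundle has rank $d+\kappa_m$, for a constant $\kappa_m$. Put
$\pi^\dagger=\pi^*[\kappa_m]$. Over $\Bun_m^\sm$ this functor is fully
faithful, and it is t-exact for our normalization.

We say that an object of the heart on $T\times\Bun'^{\,d}$ {\em descends} if
its restriction to $T\times\pi^{-1}(\Bun^\sm_m)$ lies in the image of
$\pi^\dagger$.

\begin{thm}\label{descent}
Let $\ell\neq2$, let $E$ have rank $n$, and let $m\geq n+\Sw_x(E)$ for all
$x\in S$. Then $\CA(E^{\boxtimes d})$ descends for every $d$.
\end{thm}

\begin{lem}\label{criterion}
The objects that descend are closed under subquotients and extensions. For
$T=\on{pt}$, an object $\CK$ of the heart descends if and only if
\begin{equation}\label{Euler}
\chi_c\bigl(\pi^{-1}(b),\CK\otimes\CJ(\xi)\bigr)=0
\end{equation}
for all $b\in\Bun_m^\sm(k)$ and all non-constant affine functions $\xi$ on
$\pi^{-1}(b)$.
\end{lem}

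\begin{proof}
Descent is local in the smooth topology of the base, so we may trivialize the
torsor. Then $\CK$ descends if and only if its Fourier transform vanishes off
the zero section. The first assertion follows from the exactness of the Fourier
transform. Up to sign, \eqref{Euler} is the Euler characteristic of a stalk of
this transform. A non-zero perverse sheaf has a stalk with non-zero Euler
characteristic, namely at a general point of a component of its support.
\end{proof}

\ssec{Reduction modulo $\ell$}

Call two local systems {\em congruent} if their reductions modulo $\ell$ have
the same semisimplification. By the Brauer--Nesbitt theorem, this holds if and
only if their traces agree on all elements of the fundamental group whose
profinite order is prime to $\ell$. Congruent local systems have the same Euler
characteristic. On a curve they also have the same Swan conductors.

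\begin{lem}\label{congruent}
For $\CK=\CA(E^{\boxtimes d})$, the left side of \eqref{Euler} depends only on
the congruence class of $E$.
\end{lem}

\begin{proof}
Put $Y=\rho^{-1}\pi^{-1}(b)$, which is of finite type over $k$. By
\eqref{kernel}, the number in question is
$\pm\chi_c(Y,\beta^*\CL(E^{\boxtimes d})\otimes\CJ(\ev+\xi))$.

Divide $Y$ into smooth connected strata, independently of $E$, with two
properties. First, $Y\times_{U^{(d)}}U^d$ is finite \'etale over each stratum,
up to a universal homeomorphism. Second, the Springer sheaf is lisse on these
covers. On a stratum, $\CH^i\CL(E^{\boxtimes d})$ is then a local system with
fiber
$$\Bigl(\bigoplus_\uy\CH^i\Spr(\La_\uy)\otimes E_{y_1}\otimes\dots\otimes
E_{y_d}\Bigr)^{\Sigma_d},$$
where $\uy$ runs over the orderings of the divisor.

Let $g$ be an element of the fundamental group of the stratum, of order prime
to $\ell$. Its trace on this fiber is the average over $w\in\Sigma_d$ of the
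traces of $gw$ on the direct sum. Each of these is a linear combination, with
coefficients independent of $E$, of products of traces $\on{Tr}(g^e,E_y)$,
where $g^e$ fixes the point $y$ of the divisor. Such a power $g^e$ acts on
$E_y$ through an element of $\Ga$ of order prime to $\ell$. So congruent $E$
give congruent local systems on each stratum. They remain congruent after
tensoring with $\CJ(\ev+\xi)$.
\end{proof}

We will use de Jong's conjecture \cite[Conjecture~2.3]{dJ}, proved by Gaitsgory
\cite{Ga2} for $\ell\neq2$.\footnote{The reduction to projective curves is in
\cite[Sect.~2]{dJ}. The body of \cite{Ga2} treats $\ell>2n$, and its Appendix~A
treats the other odd primes.} It concerns a smooth curve over $\BF_q$ and a
finite field $\BF$ of characteristic $\ell$. It states that a continuous
representation of the arithmetic fundamental group over $\BF(\!(t)\!)$ has
finite image on the geometric fundamental group. This is the only place where
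we need $\ell\neq2$. The following consequence is due to de Jong and Drinfeld
\cite{dJ,Dr3}.

\begin{lem}\label{lift}
Every local system on $U$ is congruent to a direct sum of irreducible local
systems, each isomorphic to its pull-back under a power of Frobenius.
\end{lem}

\begin{proof}
Let $\bar E$ be an absolutely irreducible constituent of the reduction. It has
finite monodromy, so it is fixed by a power $\on{Fr}$ of Frobenius. Since $U$
is affine, $H^2(U,\End\bar E)=0$. The deformation ring of $\bar E$ is therefore
a power series ring in $h$ variables over a finite extension $\mathfrak o$ of
${\mathbb Z}_\ell$. The fixed locus $Z$ of $\on{Fr}$ contains the closed point
and is cut out by $h$ equations.

An $\BF[[t]]$-point of $Z$ gives a representation that extends to the
arithmetic fundamental group. Its geometric image is finite, so its traces are
constant. A deformation of an absolutely irreducible representation is
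determined by its traces, so the point is constant. Hence the special fiber of
$Z$ is finite. As $\dim Z\geq1$, the scheme $Z$ has a point of characteristic
$0$. This is the required lift of $\bar E$.
\end{proof}

\ssec{An automorphic form}\label{form}

By Lemmas~\ref{criterion}, \ref{congruent} and \ref{lift}, it suffices to prove
\eqref{Euler} when $E=\bigoplus E_i$, with each $E_i$ as in Lemma~\ref{lift}.
Fix $b$ and $\xi$. Choose $q$ so that $X$, the points of $S$, the $E_i$, $b$
and $\xi$ are defined over $\BF_q$. Identify $\La$ with ${\mathbb C}$. Let $F$
be the function field over $\BF_{q^r}$, and $\BA$ its ring of ad\`eles.

Choose Weil structures on the $E_i$ with determinants of finite order. By
Lafforgue's theorem \cite{Lf}, the dual of $E_i$ corresponds to a cuspidal
representation over $F$. It is unramified on $U$, with the matching Satake
parameters. Its conductor at $x\in S$ is the Artin conductor of $E_i$.

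Now rescale the Weil structures by constants, independent of $r$, whose
absolute values are far apart. Let $\Pi$ be parabolically induced from the
resulting twists of the cuspidal representations, ordered so that the
Eisenstein series converge absolutely. Its local components are irreducible and
generic. The Eisenstein series realize $\Pi$ in automorphic forms. Their
Whittaker coefficient is a convergent product of Jacquet integrals and is not
identically zero \cite{MW,Sha}. The conductor $c_x$ of $\Pi_x$ satisfies
$c_x\leq n+\Sw_x(E)\leq m$.

Let $a$ be a diagonal ad\`ele with first entry $1$ that represents
$\bigoplus A_i$ with its trivialization along $S$. Let $N_n\subset GL_n$ be the
upper triangular unipotent subgroup. The function $\psi(\ev)$, where $\psi$ is
extended to $\BF_{q^r}$ by the trace, comes from a non-degenerate character
$\eta$ of $a^{-1}N_n(F)a\backslash N_n(\BA)$. At $y\in U$ the character
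$\eta_y$ is unramified. At $x\in S$ its restriction to $N_n(\CO_x)$ is
$\psi\circ\chi$. Put
$$W_\varphi(g)=\int\varphi(aug)\,\eta(u)^{-1}du,\qquad\varphi\in\Pi.$$
By the uniqueness of Whittaker models, every product of local Whittaker
functions, almost all of them normalized spherical, has this form. At $y\in U$
we take the spherical function with $W_y(1)=1$.

At $x\in S$, let $t$ be a uniformizer. Let $K\subset GL_n(\CO_x)$ be the group
of matrices $g$ that are upper triangular unipotent modulo $t$ and satisfy
$ge_1\equiv e_1\bmod t^m$. We have $K=N_n(\CO_x)\cdot K^-$, where $K^-$ is the
lower triangular part of $K$. We claim that $\Pi_x$ has a Whittaker function
$W_x$ with $W_x(1)\neq0$ that is right equivariant under $(K,\psi\circ\chi)$.

Put $\varpi=\on{diag}(t^{n-1},\dots,t,1)$. The character
$u\mapsto\eta_x(\varpi u\varpi^{-1})$ is unramified. By the theory of the
essential vector \cite{JPSS}, there is a Whittaker function $W^0$ for it, with
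$W^0(1)\neq0$, that is invariant under
$$\{g\in GL_n(\CO_x):ge_1\equiv e_1\bmod t^{c_x}\}.$$
(To pass from the last row to the first column, apply the outer automorphism of
$GL_n$ that preserves $N_n$.) The function $g\mapsto W^0(\varpi^{-1}g\varpi)$
is a Whittaker function for $\eta_x$. It is right invariant under $K^-$, since
$m\geq c_x$. Averaging it over $K$ against $(\psi\circ\chi)^{-1}$ does not
change its value at $1$. This proves the claim.

Let $\varphi$ be the form with $W_\varphi=\prod W_y$. It is a function on
$\Bun_m(\BF_{q^r})$, equivariant under $(N,\psi\circ\chi)$, and
$W_\varphi(1)\neq0$.

\ssec{Computation of traces}

The Fourier inversion in the proof of Lemma~\ref{complete} applies equally to
functions. On $\Bun'^{\,d}(\BF_{q^r})$ it gives
$$\varphi\circ\pi=\sum_\mu W_\varphi(t^{-\mu})\cdot\rho^\mu_!\,\psi(\ev).$$
Here $\mu$ runs over the rational dominant sequences of degree $d$,
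$\rho^\mu_!$ is summation over fibers, and $t^{-\mu}$ is the diagonal ad\`ele
that represents $\bigoplus\CO(D_i)$.

For a partition $\la=(\la_1\geq\la_2\geq\dots)$ put $n(\la)=\sum(i-1)\la_i$,
and let $s_\la$ be its Schur function. Shintani's formula \cite{Shi} reads
\begin{equation}\label{Shintani}
W_\varphi(t^{-\mu})=W_\varphi(1)\,q^{-r(n-1)d/2}
\prod_{y}q_y^{\,n(\mu_y)}s_{\mu_y}(\on{Fr}_y,E).
\end{equation}

The trace function of $\CA(E^{\boxtimes d})$ has an expansion of the same
shape, as in \cite{FGKV}. By the proof of Lemma~\ref{CS}, the coefficient of
$\rho^\mu_!\psi(\ev)$ is, up to a constant depending on $d$, the trace on the
stalk at the point $\mu$ of the summand with index $\mu$ in \eqref{Springer}.
The stalk of $\IC_\mu\otimes M_\mu$ at that point is the top cohomology of a
Springer fiber, whose dimension over a point $y$ is $n(\mu_y)$. So this
coefficient is the product over $y$ in \eqref{Shintani}.

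Thus the trace function of $\CA(E^{\boxtimes d})$ on $\Bun'^{\,d}(\BF_{q^r})$
is a multiple of $\varphi\circ\pi$. It is constant on $\pi^{-1}(b)$, so its sum
against $\psi(\xi)$ is zero. This holds for every $r$. Hence all powers of
Frobenius have trace zero on
$R\Gamma_c(\pi^{-1}(b),\CA(E^{\boxtimes d})\otimes\CJ(\xi))$, and the Euler
characteristic of this complex vanishes. This proves
Theorem~\ref{descent}.\qed

\section{The category of Hecke-finite sheaves}\label{sect main}

\ssec{Strategy of the proof}

We compare both sides of the Main Theorem with a third category. A
{\em system of degree $c$} over $T$ is a collection of objects
$\CG_j\in\sR_T^{c+nj}$, indexed by the integers $j$ with $c+nj\geq0$, together
with isomorphisms $\partial\CG_{j+1}\simeq\CG_j$.

For $\CF\in\D^\psi(T\times\Bun_m^c)$ put
$$\CF_j=(\theta^{-j})^*\CF,\qquad \sC_j(\CF)=\sC(\pi^\dagger\CF_j).$$
These coefficients do not change when $m$ is increased. If they are lisse, then
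by Lemma~\ref{translation} their $i$th cohomology sheaves form a system, for
each $i$.

\begin{prop}\label{automorphic}
Suppose that all $\sC_j(\CF)$ are lisse. Then $\CF[\dim T]$ is perverse if and
only if they are all concentrated in degree $0$. The functor
$\CF\mapsto(\sC_j(\CF))$ is an equivalence between the objects satisfying these
conditions and the systems for which all $\CA(\CG_j)$ descend. Its inverse is
exact.
\end{prop}

For $T=\on{pt}$, call a collection of systems, one of each degree,
{\em finite} if two conditions hold. All its terms come from representations of
the groups $\Ga^d\rtimes\Sigma_d$, and only finitely many irreducible
representations of $\Ga$ occur in them. For $\sM\in\QCoh(\Loc)$, the commuting
actions of $\Ga$ through the $d$ tensor factors make $\sM\otimes\sV^{\otimes d}$
a representation of $\Ga^d\rtimes\Sigma_d$.

\begin{prop}\label{spectral}\hfill

\noindent{\em (a)} The functor that sends $\sM$ to the collection
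$$\CG_j=\bigl(\sM\otimes\sV^{\otimes(c+nj)}\otimes{\det}^{-j}\bigr)^{\sG},
\qquad c\in{\mathbb Z},$$
is an equivalence between $\QCoh(\Loc)^{\on{adm}}$ and finite collections of
systems.

\noindent{\em (b)} For admissible $\sM$, every irreducible constituent of
$\CG_j$ is a constituent of $E^{\boxtimes(c+nj)}$ for some $E$ of rank $n$, all
of whose constituents occur in $\sM\otimes\sV$.
\end{prop}

\ssec{Proof of Proposition~\ref{automorphic}}

Put $B_j=\theta^{-j}(\Bun_m^{\sm,c+nj})$. These quasi-compact open substacks
increase with $j$ and exhaust $\Bun^c_m$. Over the smooth locus,
Theorem~\ref{structure}(2) gives
$$\pi^\dagger({}^pH^i\CF_j)\simeq\CA(\CH^i\sC_j(\CF)),$$
where perverse cohomology on the left is normalized by $\dim T$. So if the
coefficients lie in degree $0$, then $\CF[\dim T]$ is perverse over each $B_j$.

Conversely, let $\CF[\dim T]$ be perverse, and let $i\neq0$. For $j'\geq j$,
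Lemma~\ref{translation} identifies $\CA(\CH^i\sC_j(\CF))$ with the pull-back of
$\CA(\CH^i\sC_{j'}(\CF))$ under $\theta^{j'-j}$. It therefore vanishes over
$\theta^jB_{j'}$ for all $j'$, so it is zero. By Theorem~\ref{structure}(1) we
get $\CH^i\sC_j(\CF)=0$.

By Theorem~\ref{structure}(3) and Lemma~\ref{translation}, a system is the same
as a sequence of objects $\CK_j=\CA(\CG_j)$ with isomorphisms
$\theta^*\CK_{j+1}\simeq\CK_j$. Suppose that all $\CK_j$ descend. Transport the
descent of $\CK_j$ to $T\times B_j$. Since $\pi^\dagger$ is fully faithful over
the smooth locus, these shifted perverse sheaves are compatible, and they glue
to an object $\CF$. This construction is exact.

For each $j'\geq j$ we have an isomorphism $\pi^\dagger\CF_j\simeq\CK_j$ over
$\theta^jB_{j'}$. These isomorphisms of shifted perverse sheaves are compatible,
so they glue. Thus $\CF$ gives back the system. Starting instead from $\CF$,
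the construction returns $\CF|_{B_j}$ on each $B_j$. The two functors are
therefore mutually inverse.\qed

\ssec{Proof of Proposition~\ref{spectral}}

(a) First forget the action of $\Ga$. By Schur--Weyl duality,
$$\CG_j=\bigoplus_\la M_\la\otimes(\sM\otimes\sV_\la\otimes{\det}^{-j})^\sG,$$
where $\la$ runs over the partitions of $c+nj$ with at most $n$ parts. The
functor $\partial$ removes the first column of $\la$ if it has length $n$, and
kills $M_\la$ otherwise. So systems of representations of the symmetric groups,
in all degrees, are equivalent to representations $\sM$ of $\sG$ with finite
multiplicities.

Under this equivalence $\sM\otimes\sV$ corresponds to restriction from
$\Sigma_d$ to $\Sigma_{d-1}$. The first factor of $\Ga^d$ commutes with
$\Sigma_{d-1}$ and with $\partial$. Its action on the system is thus the same
as a $\sG$-linear action of $\Ga$ on $\sM\otimes\sV$. The actions of the other
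factors are obtained by conjugating with $\Sigma_d$. They commute with each
other if and only if the two actions of $\Ga$ on $\sM\otimes\sV\otimes\sV$
commute, that is, if and only if the entries $\gamma_{ab}$ commute. The
continuity and finiteness conditions on the two sides match.

(b) Put $d=c+nj$. Choose a finite-dimensional $\sG$-stable subspace
$\sM_0\subset\sM$ such that $\CG_j\subset\sM_0\otimes\sV^{\otimes d}$. Let
$\sM_1$ be the module it generates under the $\gamma_{ab}$. Let
$R\subset\End(\sM_1)$ be the commutative algebra generated by these operators.
Restriction embeds $R$ in $\Hom(\sM_0,\sM)$.

The subspace $\sM_0\otimes\sV$ generates a finite-dimensional representation of
$\Ga$. Hence the $\gamma_{ab}$ span a finite-dimensional subspace of $R$, and
$R$ is finitely generated. Moreover $R\otimes\sV$ embeds in a sum of copies of
$\sM\otimes\sV$. So each $\La$-point $z$ of $\Spec R$ defines a continuous rank
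$n$ representation $E_z$, all of whose constituents occur in $\sM\otimes\sV$.

The group algebra of $\Ga^d\rtimes\Sigma_d$ acts on $\CG_j$ through its image
$B$ in $R\otimes\End(\sV^{\otimes d})$, which is finite-dimensional. By the
Nullstellensatz, the kernel of $B\to\prod_z\End(E_z^{\otimes d})$ consists of
matrices with nilpotent entries. It is thus a nilpotent ideal. Every simple
$B$-module is therefore a constituent of some $E_z^{\otimes d}$.\qed

\ssec{Hecke functors}\label{Hecke}

The functor $\sH$ commutes with $\pi^\dagger$ and $\theta^*$, and
$\sC\circ\sH=\sC$. Suppose that $\CF$ corresponds to a system $(\CG_j)$. Then
$\sH^{\boxtimes e}(\CF)$ corresponds to the system over $T=U^e$ obtained by
regarding $e$ of the variables of $\CG_j$ as parameters. The transition maps
agree because this can be checked where the parameters differ from $y_0$, and
Hecke functors at distinct points commute. In the same way, the symmetry of
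$\sH^{\boxtimes e}$ over $U^e_\circ$ corresponds to permuting the parameters.
In terms of Proposition~\ref{spectral}, the new system is that of
$\sM\otimes\sV^{\otimes e}$ with its action of $\Ga^e$.

\ssec{Completion of the proof of the Main Theorem}

Let $\CF$ be Hecke-finite, and put $d=c+nj$. We have
$$\sC_j(\CF)=c_0\bigl(\pi^\dagger\sH^{\boxtimes d}\CF_j\bigr)[\dim\CN],$$
and $\CN$ is quasi-compact. So $\sC_j(\CF)$ is lisse. Its cohomology sheaves
are successive extensions of products $E_1\boxtimes\dots\boxtimes E_d$, with
the $E_i$ in a fixed finite set.

Such extensions come from representations of $\Ga^d$. Indeed, the affine curve
$U$ is a $K(\pi,1)$. By the K\"unneth formula, the map
$H^\bullet(\Ga^d,L)\to H^\bullet(U^d,L)$ is an isomorphism for irreducible
representations $L$ of $\Ga^d$, and hence for all of them. So
Proposition~\ref{automorphic} attaches to $\CF$ a finite collection of systems.
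By Proposition~\ref{spectral}(a) we obtain a fully faithful functor $\Psi$.

Conversely, let $\sM$ be admissible. The local systems $E$ in
Proposition~\ref{spectral}(b) have finitely many semisimplifications. So a
single $m$ satisfies the hypothesis of Theorem~\ref{descent} for all of them.
The functor $\CA$ is exact, so Lemma~\ref{criterion} shows that all
$\CA(\CG_j)$ descend. Proposition~\ref{automorphic} now gives a perverse sheaf
$\CF$ on $\Bun_m$ with the prescribed systems.

It remains to see that $\CF$ is Hecke-finite. Consider $\CG_j$ as a
representation of $\Ga^e\times(\Ga^{d-e}\rtimes\Sigma_{d-e})$. It has a
filtration with quotients $E_1\boxtimes\dots\boxtimes E_e\boxtimes\CG'$, where
the $E_i$ occur in $\sM\otimes\sV$. By Sect.~\ref{Hecke}, the object
$\pi^\dagger\sH^{\boxtimes e}(\CF_j)$ is then filtered by the objects
$E_1\boxtimes\dots\boxtimes E_e\boxtimes\CA(\CG')$. These descend by
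Lemma~\ref{criterion}, and their descents are again external products. This
gives the required property on each member of an exhausting family of open
substacks.

Thus $\Psi$ is an equivalence. Its inverse is exact by
Proposition~\ref{automorphic}, and the compatibility with $\sH$ was established
in Sect.~\ref{Hecke}.\qed

\ssec{Proof of the corollaries}

An eigensheaf is Hecke-finite. Let $\sM=\Psi(\CF)$, and apply
Proposition~\ref{automorphic} with $T=U$ and $T=U^2$. By Sect.~\ref{Hecke}, an
isomorphism $\sH(\CF)\simeq E\boxtimes\CF$ is the same as a $\Ga$-equivariant
isomorphism $\sM\otimes\sV\simeq\sM\otimes E_{y_0}$ in $\QCoh(\Loc)$. The
symmetry condition says that its matrix entries commute.

So an eigen-structure makes $\sM$ a $\sG$-equivariant module over the algebra
of functions on the $\sG$-torsor $\on{Isom}(\sV,E_{y_0})$. The operators
$\gamma_{ab}$ are determined by this module structure. Conversely, every such
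module with finite-dimensional $\sM^\sG$ is admissible and has an
eigen-structure. These modules are equivalent to finite-dimensional vector
spaces, via $\sM\mapsto\sM^\sG$.

The terms of the corresponding systems are multiples of $E^{\boxtimes d}$. By
Theorem~\ref{descent}, they give sheaves on $\Bun_m$ for the stated $m$. If $E$
is irreducible, then so is $\CL(E^{\boxtimes d})$, and hence so is
$\CA(E^{\boxtimes d})$. Thus $\Aut_E$ is irreducible or zero on each $B_j$. It
is non-zero on $\Bun_m^c$, since its coefficients are non-zero. This proves
Corollary~\ref{mult one}.

Now let $\sM$ be a simple admissible object. In the notation of the proof of
Proposition~\ref{spectral}(b), $\sM=\sM_1$ is a faithful finitely generated
$R$-module. Let $I$ be the ideal of a closed $\sG$-orbit in $\Spec R$. By
Nakayama's lemma $I\sM\neq\sM$, so $I\sM=0$. Closed orbits correspond to
semisimple local systems $E$. Simple equivariant sheaves on such an orbit
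correspond to irreducible representations of the automorphism group of $E$, and
they are all admissible. This proves Corollary~\ref{simple}.\qed

\ssec{The de Rham setting}\label{de Rham}

Let now $k=\La={\mathbb C}$. Replace constructible complexes by holonomic
complexes of D-modules, and the Artin--Schreier sheaf by the exponential
D-module. Local systems become vector bundles with connection, with arbitrary
irregular singularities at $S$. The group $\Ga$ becomes the Tannakian group of
this category, and continuous representations become algebraic ones.

The results from \cite{La1,FGV1} that we used hold for D-modules. So all of
Sect.~\ref{sect Whit}, Lemma~\ref{criterion} and the arguments of the present
section remain valid. Finite fields were used only to prove
Theorem~\ref{descent}. By Proposition~\ref{automorphic} and the proof of
Corollary~\ref{mult one}, the conclusion of that theorem holds for given $E$
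and $m$ exactly when $\Bun_m$ carries a non-zero eigensheaf with eigenvalue
$E$. Also, $E^{\boxtimes d}$ has the same constituents as the $d$th power of
the semisimplification of $E$. We obtain:

\begin{thm}\label{dR}
In the de Rham setting, the functor
$\Psi:\Whit^{\on{fin}}\to\QCoh(\Loc)^{\on{adm}}$ is fully faithful and
compatible with the Hecke functors. For every $E$ and $m$, the category of
holonomic Hecke eigensheaves on $\Bun_m$ with eigenvalue $E$ is zero or
equivalent to that of finite-dimensional vector spaces. The functor $\Psi$ is
an equivalence if and only if every semisimple $E$ has a non-zero eigensheaf
for some $m$.
\end{thm}

In particular, consider a holonomic eigensheaf with this level structure that
is obtained by localizing modules of critical level, as in \cite{BD,FG2}. Up to
multiplicity, it depends only on the underlying connection, and not on the oper
or the modules used to construct it.

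\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin,
N.~Rozenblyum and Y.~Varshavsky, {\em The stack of local systems with
restricted variation and geometric Langlands theory with nilpotent singular
support}, arXiv:2010.01906.

\bibitem[BD]{BD} A.~Beilinson and V.~Drinfeld, {\em Quantization of Hitchin's
integrable system and Hecke eigensheaves}, preprint.

\bibitem[Be]{Be} D.~Beraldo, {\em Loop group actions on categories and
Whittaker invariants}, Adv. Math. {\bf 322} (2017); {\em On the extended
Whittaker category}, Selecta Math. {\bf 25} (2019).

\bibitem[BM]{BM} W.~Borho and R.~MacPherson, {\em Repr\'esentations des groupes
de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes},
C. R. Acad. Sci. Paris {\bf 292} (1981).

\bibitem[dJ]{dJ} A.~J.~de Jong, {\em A conjecture on arithmetic fundamental
groups}, Israel J. Math. {\bf 121} (2001).

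\bibitem[Dr1]{Dr1} V.~Drinfeld, {\em Two-dimensional $\ell$-adic
representations of the fundamental group of a curve over a finite field and
automorphic forms on $GL(2)$}, Amer. J. Math. {\bf 105} (1983).

\bibitem[Dr2]{Dr2} V.~Drinfeld, {\em Two-dimensional $\ell$-adic
representations of the Galois group of a global field of characteristic $p$ and
automorphic forms on $GL(2)$}, J. Soviet Math. {\bf 36} (1987).

\bibitem[Dr3]{Dr3} V.~Drinfeld, {\em On a conjecture of Kashiwara},
Math. Res. Lett. {\bf 8} (2001).

\bibitem[Fa]{Fa} J.~F{\ae}rgeman, {\em Motivic realization of rigid $G$-local
systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FG1]{FG1} E.~Frenkel and D.~Gaitsgory, {\em Local geometric Langlands
correspondence: the spherical case}, arXiv preprint, November 2007.

\bibitem[FG2]{FG2} E.~Frenkel and D.~Gaitsgory, {\em Local geometric Langlands
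correspondence and affine Kac--Moody algebras}, arXiv:math/0508382.

\bibitem[FGKV]{FGKV} E.~Frenkel, D.~Gaitsgory, D.~Kazhdan and K.~Vilonen,
{\em Geometric realization of Whittaker functions and the Langlands
conjecture}, J. Amer. Math. Soc. {\bf 11} (1998).

\bibitem[FGV1]{FGV1} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\em Whittaker
patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math.
{\bf 153} (2001).

\bibitem[FGV2]{FGV2} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, {\em On the
geometric Langlands conjecture}, J. Amer. Math. Soc. {\bf 15} (2002).

\bibitem[Ga1]{Ga1} D.~Gaitsgory, {\em On a vanishing conjecture appearing in
the geometric Langlands correspondence}, Ann. of Math. {\bf 160} (2004).

\bibitem[Ga2]{Ga2} D.~Gaitsgory, {\em On de Jong's conjecture},
Israel J. Math. {\bf 157} (2007).

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, {\em Geometric Langlands in
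positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[He]{He} J.~Heinloth, {\em Coherent sheaves with parabolic structure
and construction of Hecke eigensheaves for some ramified local systems},
Ann. Inst. Fourier {\bf 54} (2004).

\bibitem[HNY]{HNY} J.~Heinloth, B.~C.~Ng\^o and Z.~Yun, {\em Kloosterman
sheaves for reductive groups}, Ann. of Math. {\bf 177} (2013).

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika,
{\em Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann.
{\bf 256} (1981); correction by H.~Jacquet, Pacific J. Math. {\bf 260} (2012).

\bibitem[KY]{KY} M.~Kamgarpour and L.~Yi, {\em Geometric Langlands for
hypergeometric sheaves}, arXiv:2006.10870.

\bibitem[Lf]{Lf} L.~Lafforgue, {\em Chtoucas de Drinfeld et correspondance de
Langlands}, Invent. Math. {\bf 147} (2002).

\bibitem[LZ]{LZ} V.~Lafforgue and X.~Zhu, {\em D\'ecomposition au-dessus des
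param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[La1]{La1} G.~Laumon, {\em Correspondance de Langlands g\'eom\'etrique
pour les corps de fonctions}, Duke Math. J. {\bf 54} (1987).

\bibitem[La2]{La2} G.~Laumon, {\em Transformation de Fourier, constantes
d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES
{\bf 65} (1987).

\bibitem[Lu]{Lu} G.~Lusztig, {\em Green polynomials and singularities of
unipotent classes}, Adv. Math. {\bf 42} (1981).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, {\em Spectral
decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem[OA]{OA} OpenAI, {\em Constructible tame Hecke eigensheaves in positive
characteristic} and {\em Tame Hecke eigensheaves with several marked points},
preprints, github.com/openai/math, October 2026.

\bibitem[Ra]{Ra} S.~Raskin, {\em $\CW$-algebras and Whittaker categories},
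Selecta Math. {\bf 27} (2021).

\bibitem[Sha]{Sha} F.~Shahidi, {\em Eisenstein series and automorphic
$L$-functions}, Amer. Math. Soc., 2010.

\bibitem[Shi]{Shi} T.~Shintani, {\em On an explicit formula for class-1
``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad.
{\bf 52} (1976).

\end{thebibliography}

\end{document}
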